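\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\sk}{\mathsf k}
\newcommand{\pp}{\mathsf p}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title[Large data scattering around a vortex]{Scattering of large equivariant solutions of the Gross-Pitaevskii equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
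We study the two-dimensional Gross-Pitaevskii equation in the equivariance class of a vortex of any degree, the radial class included. For smooth and localized perturbations of arbitrary size, we prove that the solution splits asymptotically into the vortex and a free Bogoliubov wave, with an error which vanishes in the energy norm. The main obstacle is the ring dark soliton, which travels along the sound cone and is critical for the energy. We rule it out by a rigidity theorem for the cylindrical KdV equation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Gross-Pitaevskii equation and its vortices}
This article describes the large time behavior of solutions of
\begin{equation}\label{GP}\tag{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad x\in\R^2,
\end{equation}
of the form $\psi=w(t,r)e^{in\theta}$, for a fixed integer $n\ge0$. Negative degrees follow by reflection. Each class contains a stationary solution $V=\rho(r)e^{in\theta}$ with $\rho\geq0$ and $\rho(\infty)=1$. It is the vortex of degree $n$ if $n\ge1$, and the constant $1$ if $n=0$.

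We compare $\psi$ with $V$ through the excess density and the radial current,
$$
U=(\sigma,j),\qquad \sigma=|w|^2-\rho^2,\qquad j=\Im(\overline w\,w_r).
$$
The energy in excess of that of the vortex is conserved and nonnegative:
$$
E=\int_0^\infty e\;r\dd r,\qquad e=|Dw|^2+\tfrac12\sigma^2,\qquad Dw=w_r-\frac{\rho'}{\rho}w .
$$

\subsection{Free Bogoliubov waves}
Far from the origin, the linearization of \eqref{GP} is $\partial_tU=\cG U$, where
$$
\cG(\sigma,j)=(-2\dv j,\,-\partial_rL\sigma),\qquad L=1-\tfrac12\Delta,\qquad \dv j=j_r+\frac jr .
$$
Its dispersion relation is $\lambda(\xi)=|\xi|\sqrt{2+|\xi|^2}$, so that the speed of sound is $\sqrt2$. The group $e^{t\cG}$ is unitary on the linear energy space $\cX$, whose norm is
$$
\|(\sigma,j)\|_{\cX}^2=\int_0^\infty\left(\tfrac12\sigma^2+\tfrac14\sigma_r^2+j^2\right)r\dd r .
$$

\subsection{Earlier work}
The Cauchy problem with nonzero degree was solved in \cite{BS}. For $n=1$, linear stability goes back to \cite{WX} and orbital stability was proved in \cite{GPS}. Collot, Germain and Pacherie \cite{CGP}, and independently L\"uhrmann, Schlag and Shahshahani \cite{LSS}, built the distorted Fourier transform of the equivariant linearization around this vortex, and dispersive estimates are obtained in \cite{CGP}. The stated goal of these works is nonlinear asymptotic stability. For the degree-one vortex of the abelian Yang-Mills-Higgs model, asymptotic stability is proved in \cite{LPPSS}.

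Around the constant $1$, small solutions scatter in dimension three and higher \cite{GNT1,GNT3}, while in the plane the final state problem was solved in \cite{GNT2}. Guo, Hani and Nakanishi \cite{GHN} treated radial data of small energy in dimension three, and conjectured that smallness can be dropped under radial symmetry. We prove a statement of this kind in the plane, where dispersion is weaker, and in every degree.

\subsection{Ring dark solitons}
The following heuristic shows what is specific to large data in the plane. A circular sound pulse of width $t^{1/3}$ and amplitude $t^{-2/3}$, located near $r=\sqrt2\,t$, has an energy of order one. At this scale dispersion, nonlinearity and curvature have the same size for all time, and the pulse obeys the cylindrical KdV equation
\begin{equation}\label{cKdV}\tag{cKdV}
a_s+\tfrac14a_{xxx}-\tfrac38s^{-1/2}(a^2)_x=0,\qquad s>0,
\end{equation}
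whose scaling preserves the $L^2$ norm. In the adiabatic approximation, pulses of large energy keep their shape and their energy. They are the ring dark solitons of Kivshar and Yang \cite{KY}; see \cite{HPS} for rigorous results on \eqref{cKdV} as a long wave model. A proof of scattering has to show that all such pulses end up dissolving, although the nonlinearity does not become small in relative terms.

\subsection{Main results}

\subsubsection{Scattering}

\begin{thm}[Resolution into vortex and radiation]\label{main}
Let $n\ge0$, and let $\psi_0=w_0(r)e^{in\theta}$ satisfy
$$
\psi_0-V\in H^2(\R^2),\qquad |x|(\psi_0-V)\in L^2(\R^2).
$$
Then the solution of \eqref{GP} with data $\psi_0$ has the following behavior as $t\to+\infty$.
\begin{itemize}
\item[(i)] \emph{Scattering.} There exists $U_+\in\cX$ such that
$$
\|U(t)-e^{t\cG}U_+\|_{\cX}\longrightarrow0,\qquad \|U_+\|_\cX^2=E .
$$
\item[(ii)] \emph{Convergence to the vortex.} There holds $\||\psi(t)|-\rho\|_{L^\infty}\to0$, and there is a real function $\gamma$ such that $e^{-i\gamma(t)}\psi(t)\to V$ locally uniformly.
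\end{itemize}
\end{thm}

\begin{rem}
\begin{itemize}
\item There is no smallness assumption, and $w$ may vanish away from the origin. The same result holds as $t\to-\infty$.
\item The identity $\|U_+\|_\cX^2=E$ says that all the excess energy leaves as linear waves. None stays near the core or on the sound cone.
\item The proof uses compactness and gives no rate. We do not show that $\gamma(t)$ converges, and we say nothing about non-equivariant perturbations.
\end{itemize}
\end{rem}

\subsubsection{A priori estimates}
The first ingredient does not need the weight $|x|$. It involves the density
$$
\cE=|w_t|^2+e+\frac{\nu^2}{r^2},\qquad \nu=\frac1r\int_0^r\sigma\,s\dd s .
$$

\begin{thm}[Uniform regularity and local decay]\label{apriori}
If $\psi_0\in V+H^2$ is equivariant, the solution is global in $V+H^2$, and there is $c_0\in(0,\frac13]$ such that
\begin{gather}
\sup_t\big(\|w_t\|_{L^2}+\|w\|_{L^\infty}+\|\sigma\|_{H^2}+\|j\|_{H^1}\big)<\infty,\label{unif}\\
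\int_0^\infty\!\!\int_0^\infty(1+r/R)^{-5/4}\,\cE\,r\dd r\dd t\lesssim R\qquad\mbox{for all }R\ge1,\label{ILED}\\
\int_1^\infty\!\!\int_0^{c_0t}\cE\,r\dd r\,\frac{\dd t}t<\infty,\qquad \lim_{t\to\infty}\int_0^{c_0t/2}(e+\sigma_r^2+j^2)\,r\dd r=0.\label{PE}
\end{gather}
\end{thm}

\subsubsection{Rigidity for the cylindrical KdV equation}
The second ingredient is a uniqueness theorem which holds up to the singular time $s=0$.

\begin{thm}[Rigidity]\label{rigid}
Let $J\subset(0,\infty)$ be an interval and $1<p<2$. Let $a\in L^\infty_{\rm loc}(J;L^2\cap L^p(\R))$ be a real, weakly continuous solution of \eqref{cKdV} in the sense of distributions. If $\inf_{s\in J}\|a(s)\|_{L^p}=0$, then $a=0$.
\end{thm}

\subsection{Organization of the paper}

\textit{Sections \ref{secnot} and \ref{secgen}} contain notations, a monotonicity property of the profile, and elliptic bounds.

\smallskip
\textit{Section \ref{secmor}} proves Theorem \ref{apriori} by an exact virial identity for $w/\rho$, a quotient used by Lassoued and Mironescu \cite{LM}. The multiplier is modeled on a higher order momentum of the one-dimensional equation \cite{BGSS}. A linear virial identity for the phase gradient appears in \cite{Kim}, and the first bound in \eqref{PE} is a minimal velocity estimate in the spirit of \cite{SS}.

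\smallskip
\textit{Section \ref{secnf}} constructs $U_+$ and shows that the remainder lives at frequency $t^{-1/3}$. We use a normal form \cite{Sh}, as did \cite{GNT2,GNT3,GHN}. Ours removes all the quadratic terms, and is explicit in physical space.

\smallskip
\textit{Section \ref{secrig}} proves Theorem \ref{rigid}. It relies on the Lax pair of \eqref{cKdV} \cite{CD,IS}, on a conservation law at low regularity as in \cite{KV}, and on the argument by which Bennewitz \cite{Be} proved the Borg-Marchenko theorem.

\smallskip
\textit{Section \ref{secend}} shows that a nonvanishing remainder would produce a solution forbidden by Theorem \ref{rigid}. This is the compactness and rigidity scheme of \cite{MM}, combined with a KdV limit as in \cite{BGSS,CR}.

\section{Notations}\label{secnot}

\noindent\underline{Integrals.} An integral written without its measure is taken with respect to $r\dd r$, and so are the $L^p$ norms of functions of $r$. We identify $j$ with the vector field $j\,x/r$ on $\R^2$. We write $\langle x\rangle=\sqrt{1+|x|^2}$ and $\sD=r\partial_r$. The scalar product of $\cX$ is $\langle(\sigma,j),(\varphi,\vartheta)\rangle=\int\frac12\sigma L\varphi+j\vartheta$.

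\medskip
\noindent\underline{Cut-offs.} The function $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The projectors $P_{\le\kappa}$ and $P_{>\kappa}$ are sharp Fourier cut-offs on $\R^2$.

\medskip
\noindent\underline{Hardy's inequality.} If $m\ge0$ is nonincreasing, then
\begin{equation}\label{hardy}
\int m\,\Big|\frac1{r^2}\int_0^rg\,s\dd s\Big|^2\le\int m\,|g|^2,\qquad\mbox{in particular}\qquad\int m\frac{\nu^2}{r^2}\le\int m\sigma^2 .
\end{equation}

\noindent\underline{Constants.} They depend only on $n$ and $E$ until the end of Lemma \ref{lemmor}. Afterwards they may depend on the data.

\section{Generalities}\label{secgen}

\subsection{The profile}
For $n\ge1$, the solution of $\Delta\rho-n^2r^{-2}\rho+(1-\rho^2)\rho=0$ which defines $V$ is increasing, equals $r^n$ times a smooth positive function of $r^2$, and satisfies $|\partial_r^k(1-\rho^2)|\lesssim_k\langle r\rangle^{-2-k}$; see \cite{HH,CEQ}. We set
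$$
\mu=\frac{r\rho'}\rho,\qquad h=-\frac{\mu'}r=-\Delta\log\rho,\qquad H=\frac h{\rho^2}.
$$
The equation for $\rho$ and its derivative become
\begin{equation}\label{ode}
r^2h=r^2(1-\rho^2)+\mu^2-n^2,\qquad rh'+2(1+\mu)h=2-2\rho^2(1+\mu).
\end{equation}

\begin{lem}\label{lemprofile}
There holds $0\le\mu\le n$, $0\le h\le1-\rho^2$ and $H'\le0$.
\end{lem}

\begin{proof}
Everything vanishes if $n=0$, so let $n\ge1$. Suppose that $(r_1,r_2)$ is a maximal interval on which $h<0$. Then $r_1>0$ because $h(0)=\frac1{n+1}$, and $r_2<\infty$ because $\mu\geq0$ tends to $0$. At the endpoints, $h=0$ and $h'(r_1)\le0\le h'(r_2)$. This contradicts \eqref{ode}, since $\rho^2(1+\mu)$ is strictly increasing on the interval. Hence $h\ge0$, so $\mu\le\mu(0)=n$, and then $h\le1-\rho^2$ by \eqref{ode}.

Next, \eqref{ode} gives $rH'+2(1+2\mu)H+2(1+\mu)=2\rho^{-2}$. Differentiating, we find that at a critical point of $H$,
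$$
H''=2\rho^2\Big[H(2H+1)-\frac{2\mu}{r^2\rho^4}\Big].
$$
Since $H\geq0$, $H(0^+)=\infty$ and $H(\infty)=0$, a maximal interval $(r_1,r_2)$ on which $H'>0$ would have $0<r_1<r_2<\infty$ and $H''(r_1)\ge0\ge H''(r_2)$. But the bracket is strictly increasing on such an interval.
\end{proof}

\subsection{Conservation laws}
We introduce
\begin{gather*}
d=\Re(\overline wDw)=\tfrac12\sigma_r-\frac\mu r\sigma,\qquad S=\Im(\overline ww_t),\\
\Pi=2(|w_r|^2-\rho'^2)=2|Dw|^2+\frac{4\mu}rd+\frac{2\mu^2}{r^2}\sigma,\\
\Sigma_1=\Pi+\tfrac12\sigma^2+(\rho^2-1)\sigma,\qquad \Sigma_2=\Pi-\frac{2n^2}{r^2}\sigma .
\end{gather*}
Subtracting the local conservation laws of $V$ from those of $\psi$ gives
\begin{equation}\label{cons}
\sigma_t=-2\dv j,\qquad j_t=-\partial_r(L\sigma+\Sigma_1)-\frac{\Sigma_2}r .
\end{equation}
The equation for $w$ can be written
\begin{equation}\label{weq}
(r\rho Dw)_r=r\rho g,\qquad g=-iw_t+\sigma w.
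\end{equation}
It implies $e_t=2\dv\Re(\overline w_tDw)$, as well as
\begin{equation}\label{S}
S=\dv d-|Dw|^2-|w|^2\sigma=\tfrac12\Delta\sigma-\tfrac12\Pi-\frac{n^2}{r^2}\sigma-(2\rho^2-1)\sigma-\sigma^2 .
\end{equation}

\begin{lem}[Bounds at fixed time]\label{lemell}
Assume that $\|w_t\|_{L^2}\le X$ with $X\ge3$, and let $\cE_1=\int_{r\le1}\cE$.
\begin{itemize}
\item[(i)] For any $R$, $\int_{r\le R}|Dw|^2\lesssim_R\int_{r\le R}(|w_t|^2+\sigma^2)$.
\item[(ii)] For $r\ge1$, we have $|\sigma|\lesssim r^{-1/2}$ and $|Dw|\lesssim(X/r)^{1/2}$. Moreover, with $N_2=2j^2+\frac12\sigma^2+\frac12\sigma_r^2$,
\begin{gather*}
|\Sigma_1|+|\Sigma_2|+|S+L\sigma|\lesssim e+r^{-2}e^{1/2},\\
|Dw|^2=j^2+\tfrac14\sigma_r^2+O(r^{-1/2}e),\qquad \Sigma_1=N_2+O(r^{-1/2}e+r^{-2}e^{1/2}).
\end{gather*}
\item[(iii)] We have $\|w\|_{L^\infty}^2\lesssim\log X$ and
$$
\|Dw\|_{L^\infty(0,1)}+\Big\|\frac{|j|+|d|}r+\frac{n|\sigma|}{r^2}+|\Sigma_1|+|\Sigma_2|\Big\|_{L^2(0,1)}\lesssim\cE_1^{1/2}\log X .
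$$
\end{itemize}
\end{lem}

\begin{proof}
Since $\rho$ is nondecreasing and $\|w\|_{L^2(0,r)}^2\le r^2+r\|\sigma\|_{L^2}$, \eqref{weq} yields
\begin{equation}\label{Dw}
|Dw(r)|\le\frac1r\int_0^r|g|s\dd s\lesssim(1+r^{-1/2})\big(\|w_t\|_{L^2(0,r)}+\|\sigma\|_{L^2(0,r)}\big),
\end{equation}
which gives (i).

For (ii), we use $r|F(r)|^2\le2\|F\|_{L^2(1,\infty)}\|F_r\|_{L^2(1,\infty)}$. For $F=\sigma$ we have $|\sigma_r|\lesssim|w||Dw|+|\sigma|$, so that $\sup_{r\ge1}r\sigma^2\lesssim1+\sup_{r\ge1}|\sigma|^{1/2}$, and the bound on $\sigma$ follows. For $F=Dw$ we use \eqref{weq}. The other assertions come from $|w|^2|Dw|^2=d^2+j^2$.

For (iii), integrating $(w/\rho)_r=Dw/\rho$ gives $|w(r)|\lesssim1+\int_r^1|Dw|\dd s$. We bound this integral by \eqref{Dw} for $s\le X^{-2}$, and by Cauchy-Schwarz for $s\ge X^{-2}$. This proves the bound on $w$. Therefore $\|g\|_{L^2(0,1)}^2\lesssim\cE_1\log X$. By \eqref{Dw} and \eqref{hardy}, $\|Dw\|_{L^\infty(0,1)}$ and $\|Dw/r\|_{L^2(0,1)}$ are controlled by $\|g\|_{L^2(0,1)}$, which takes care of $j$ and $d$. If $n\ge1$, integrating $(\sigma/\rho^2)_r=2d/\rho^2$ gives $r^{-2}|\sigma|\lesssim|\sigma(1)|+\int_r^1|d|s^{-2}\dd s$, and we apply the dual form of \eqref{hardy}. The bounds on $\Sigma_1,\Sigma_2$ follow.
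\end{proof}

Since $H^2(\R^2)$ is an algebra, \eqref{GP} is locally well posed in $V+H^2$, with persistence of regularity. The function $v=\psi-V$ satisfies $\Delta v=-i\psi_t+\sigma\psi+(\rho^2-1)v$, so the solution continues as long as $\|w_t\|_{L^2}$ is bounded. In the next section we may assume that $\psi_0\in V+H^\infty$. Indeed, the bounds obtained there depend only on $n$, $E$ and $\|w_t(0)\|_{L^2}$, and extend by approximation.

\section{A Morawetz estimate for large data}\label{secmor}

\subsection{The virial identity}
Let $\alpha(r)$ be smooth and equal to $1$ near $0$, with $\sD^k\alpha=O(1/r)$ at infinity for all $k$. We set
$$
A=r\alpha,\qquad b=-r\alpha'=\alpha-A',\qquad \sk=\frac\alpha2+\frac1{\rho^2}\Big(\alpha h+\frac12\Delta\alpha-\frac\mu r\alpha'\Big).
$$

\begin{lem}\label{lemvir}
There holds $\frac{\dd}{\dd t}\int A\big(\frac12\sigma j-\Re(\overline w_tDw)\big)=\int\mathcal Q$, where
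$$
\mathcal Q=2A'|w_t|^2+\Big(A'-\frac b2\Big)\sigma S-2bj^2-r\rho^2\sk'|Dw|^2+\frac{(\sk r^2\rho^6)'}{2r\rho^4}\sigma^2 .
$$
\end{lem}

\begin{proof}
By dominated convergence, we may assume that $\alpha$ has compact support. Let $u=w/\rho$ and $\eta=|u|^2-1$. In the variable $s$ defined by $\dd s=\dd r/(r\rho^2)$, the equation is
$$
iMu_t+u_{ss}=\Gamma\eta u,\qquad M=r^2\rho^4,\qquad\Gamma=\rho^2M.
$$
Let $P=\Im(\overline uu_s)$, $Q=\Im(\overline uu_t)$ and $F+iJ=\overline u_tu_s$. Then
\begin{gather*}
M\eta_t=-2P_s,\qquad P_t=Q_s+2J,\qquad 2MJ=-(|u_s|^2)_s+\Gamma\eta\eta_s,\\
(|u|^2P)_t-(|u|^2Q)_s=2(\eta_tP-\eta_sQ).
\end{gather*}
Differentiating the equation in $t$ gives
$$
MF_t=\Im(\overline u_{tss}u_s)-\Gamma\eta J-\Gamma\eta_tP+\tfrac12M(|u_t|^2)_s.
$$
We write $\Im(\overline u_{tss}u_s)=J_{ss}-2(\Im\overline u_tu_{ss})_s+\Im(\overline u_tu_{sss})$ and substitute $u_{ss}=-iMu_t+\Gamma\eta u$. The result is
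$$
MF_t=\big(J_s+2M|u_t|^2+2\Gamma\eta Q\big)_s-M_s|u_t|^2-\Gamma_s\eta Q-\Gamma(\eta_sQ+\eta_tP),
$$
where, by the previous identities,
$$
\Gamma(\eta_sQ+\eta_tP)=-2\rho^2(P^2)_s-\tfrac12\Gamma(|u|^2P)_t+\tfrac12\Gamma(|u|^2Q)_s .
$$
We integrate against $-a\dd s$, with $a=\alpha/\rho^2$, and use $2J=P_t-Q_s$. Since $2M\sk=a\Gamma+a_{ss}$, this gives
\begin{multline*}
\frac{\dd}{\dd t}\int\Big(\frac12a\Gamma\eta P-aMF+\sk MP\Big)\dd s\\
=\int\Big(\frac{(a^2M)_s}a|u_t|^2+\frac{(a^3\Gamma)_s}{2a^2}\eta Q+2\alpha_sP^2-(\sk M)_sQ\Big)\dd s,
\end{multline*}
the quotients being expanded where $a=0$. On the other hand,
$$
\frac{\dd}{\dd t}\int\sk MP\dd s=\int\Big(\sk_s|u_s|^2-\frac12(\sk\Gamma)_s\eta^2-(\sk M)_sQ\Big)\dd s .
$$
There are no boundary terms at $r=0$. Indeed, $u$ is a smooth function of $r^2$, so that $u_s$, $J$ and $a_{ss}$ are $O(r^{2n+2})$, while $a,\sk=O(r^{-2n})$, $a_s=O(1)$ and $M,J_s=O(r^{4n+2})$. Subtracting the two identities removes the terms which are linear in $P$ or $Q$. We return to the variable $r$ through $\rho^2\eta=\sigma$, $P=rj$, $\rho^2Q=S$ and $u_s=r\rho Dw$.
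\end{proof}

\subsection{Positivity}
Let $\pp:\R\to[0,1]$ be smooth and nondecreasing, with $\pp=0$ on $(-\infty,0]$ and $|\pp'|+|\pp''|\le10^{-3}$. We fix two such functions, for which, when $x$ is large,
$$
\mbox{(I)}\quad1-\pp(x)=ce^{-x/4}\mbox{ with }c>0,\qquad\qquad\mbox{(II)}\quad\pp(x)=1 .
$$
For $R\ge1$, take $\alpha(r)=\exp(-\int_{-\infty}^{\log(r/R)}\pp(x)\dd x)$. Then $\alpha=1$ for $r\le R$, $\alpha\sim(1+r/R)^{-1}$, $b=\pp\alpha$, and $A'=(1-\pp)\alpha$ is nonincreasing. In case (I), $A'\sim(1+r/R)^{-5/4}$. In case (II), $A'$ is supported in $r\lesssim R$. Given $R_1\geq 1$ and $\delta>0$, we let $\zeta=1-\chi(r/R_1)$ and
$$
\cW_R=\int A\Big(\frac12\sigma j-\Re(\overline w_tDw)\Big)-\int\beta\nu j,\qquad\beta=\frac34b+\delta\zeta A' .
$$

\begin{lem}\label{lemmor}
One can choose $R_1$ and $\delta$ so that, in both cases and for all $R\ge2R_1$,
$$
\frac{\dd}{\dd t}\cW_R\ge c\int\Big(A'\cE+\alpha\frac{\nu^2}{r^2}\Big)-CR^{-1/2}\int(1+r/R)^{-3/2}\cE .
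$$
\end{lem}

\begin{proof}
We take $R_1$ so large that $|\sigma|<\rho^2/2$ for $r\ge R_1$.

\step{Step 1: the region $r\le R$.} There $\sk=\frac12+H$. By Lemma \ref{lemprofile} and \eqref{ode},
$$
-r\rho^2\sk'\ge0,\qquad\frac{(\sk r^2\rho^6)'}{2r\rho^4}=1-\frac{\rho^2}2+\frac{\mu\rho^2}2+\mu h\ge1-\frac{\rho^2}2 .
$$
Let $\sigma_2=(\sigma-\rho^2/2)_+$, which is supported in $r\le R_1$, and $\sigma_1=\sigma-\sigma_2$. Since $|S|\le|w||w_t|$, completing the square gives
\begin{equation}\label{square}
|w_t|^2+\sigma S+\sigma_2(S+|w|^2\sigma)\ge-\tfrac14|w|^2\sigma_1^2\ge-\tfrac38\rho^2\sigma^2 .
\end{equation}
Where $\sigma_2>0$, we have $d=\frac12\partial_r\sigma_2-\frac\mu r\sigma_2$. Hence, by \eqref{S},
$$
-\int\sigma_2(S+|w|^2\sigma)\ge\int d\,\partial_r\sigma_2=\frac12\int\big((\partial_r\sigma_2)^2-h\sigma_2^2\big)\ge-\frac12\int_{r\le R}(1-\rho^2)\sigma^2 .
$$
The coefficient left in front of $\sigma^2$ is at least $\frac12-\frac38\rho^2\ge\frac18$. Thus
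$$
\int_{r\le R}\mathcal Q\ge\int_{r\le R}\Big(|w_t|^2+\frac18\sigma^2\Big).
$$

\step{Step 2: two identities away from the core.} Let $\omega$ be a weight supported in $r\ge1$, with $|\omega|+|\sD\omega|+|\sD^2\omega|\le\overline\omega$. We write $\equiv$ for equality up to $O(\int r^{-1/2}\overline\omega\,\cE)$. Lemma \ref{lemell}(ii) and an integration by parts give $\int\omega\sigma S\equiv-\int\omega(\sigma^2+\frac12\sigma_r^2)$, and therefore
\begin{equation}\label{id1}
\int\omega|Dw|^2\equiv\int\omega\Big(j^2-\frac12\sigma S-\frac12\sigma^2\Big).
\end{equation}
Since $\nu_t=-2j$ and $\dv\nu=\sigma$, \eqref{cons} gives
$$
\frac{\dd}{\dd t}\int\omega\nu j=-2\int\omega j^2+\int(\omega\sigma+\omega'\nu)(L\sigma+\Sigma_1)-\int\omega\frac\nu r\Sigma_2 .
$$
The terms containing $\Sigma_1$ or $\Sigma_2$ are errors, because $|\nu|\lesssim1$. So is $\int\omega'\nu\Delta\sigma$, after an integration by parts. Integrating $\int\omega'\nu\sigma$ by parts as well, we obtain
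\begin{equation}\label{id2}
\frac{\dd}{\dd t}\int\omega\nu j\equiv-\int\omega(2j^2+\sigma S)-\frac12\int\frac{\nu^2}{r^2}(\sD^2-2\sD)\omega .
\end{equation}

\step{Step 3: the region $r\ge R$.} There $\sk=\frac\alpha2+O(\alpha r^{-2})$ and $r\sk'=-\frac b2+O(\alpha r^{-2})$, so that
$$
\mathcal Q=A'\Big(2|w_t|^2+\sigma S+\frac{\sigma^2}2\Big)+b\Big(-\frac{\sigma S}2-2j^2+\frac{|Dw|^2}2+\frac{\sigma^2}4\Big)+O(\alpha r^{-2}\cE).
$$
The first bracket is at least $|w_t|^2+\frac18\sigma^2$, by \eqref{square}. By \eqref{id1}, the second can be replaced by $-\frac34(2j^2+\sigma S)$. This is cancelled by \eqref{id2} with $\omega=\frac34b$. We also apply \eqref{id2} and \eqref{id1} with $\omega=\delta\zeta A'$. Altogether,
\begin{multline}\label{sum}
\frac{\dd}{\dd t}\cW_R\ge\int A'\Big(|w_t|^2+\frac{\sigma^2}8\Big)+\delta\int\zeta A'\big(2|Dw|^2+2\sigma S+\sigma^2\big)+\frac12\int\frac{\nu^2}{r^2}(\sD^2-2\sD)\beta\\
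-C\delta\int_{R_1\le r\le R}r^{-1/2}\cE-C\int_{r\ge R}r^{-1/2}\alpha\,\cE,
\end{multline}
with $C$ independent of $R_1$, $\delta$ and $R$.

\step{Step 4: choice of the constants.} We compute
$$
(\sD^2-2\sD)b=\big(\pp^3+2\pp^2+\pp''-(3\pp+2)\pp'\big)\alpha,
$$
while $|(\sD^2-2\sD)(\zeta A')|\lesssim\alpha$. For $\delta$ small, it follows that
$$
\tfrac12(\sD^2-2\sD)\beta\ge\big(\tfrac34\pp^2-\tfrac1{250}\big)\alpha\ge\tfrac1{20}\alpha-\tfrac1{16}A' .
$$
By \eqref{hardy}, the last term costs only half of the term $\frac18A'\sigma^2$. Now we take $R_1$ large, so that $C\delta r^{-1/2}|Dw|^2\le\delta|Dw|^2$ for $r\ge2R_1$. On $r\le2R_1$, the term $|Dw|^2$ is controlled by Lemma \ref{lemell}(i). For $\delta$ small depending on $R_1$, all the remaining negative terms of size $\delta$ in \eqref{sum} are absorbed, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}
\step{Step 1: proof of \eqref{unif} and \eqref{ILED}.} Let $X=3+\sup_{[0,T]}\|w_t\|_{L^2}$. We have $|\cW_R|\lesssim RX$. In case (I), the error term of Lemma \ref{lemmor} is absorbed for $R$ large. Hence, for all $R\ge1$,
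\begin{equation}\label{ILEDX}
\int_0^T\!\!\int(1+r/R)^{-5/4}\cE\dd t\lesssim RX .
\end{equation}
To bound $X$, we use the identities
$$
\frac{\dd}{\dd t}\int|w_t|^2=-2\int\sigma_tS,\qquad\frac{\dd}{\dd t}\int j^2=-\int\sigma_t(L\sigma+\Sigma_1)-2\int\frac jr\Sigma_2 .
$$
When we add them and use \eqref{S}, the terms in $\Pi$ cancel. We find $E_2'=-2\int\frac jr\Sigma_2$, where
$$
E_2=\int\Big(|w_t|^2+j^2-\frac14\sigma_r^2-\frac{n^2}{r^2}\sigma^2-\frac12(3\rho^2-2)\sigma^2-\frac12\sigma^3\Big).
$$
Lemma \ref{lemell}, together with $\|n\sigma/r\|_{L^2}^2\le\|\sigma\|_{L^2}\|n^2\sigma/r^2\|_{L^2}$, gives
$$
\big|E_2-\|w_t\|_{L^2}^2\big|\lesssim X\log X,\qquad|E_2'|\lesssim(\log X)^2\cE_1+X^{1/2}\int\langle r\rangle^{-3/2}\cE .
$$
By \eqref{ILEDX}, $X^2\lesssim\|w_t(0)\|_{L^2}^2+X^{3/2}$. So $X$ is bounded independently of $T$, the solution is global, and \eqref{ILED} holds. The bounds on $\sigma$ and $j$ in \eqref{unif} follow from \eqref{S} and from $\dv j=-\Re(\overline ww_t)$.

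\step{Step 2: proof of \eqref{PE}.} We use case (II) with $R=c_0t$. We have
$$
(R\partial_R-1)A=-rA',\qquad(R\partial_R-1)\beta=\tfrac34rA''-\delta\zeta(rA''+A').
$$
Since $A'$ is a smooth nonnegative function of $r/R$ with compact support, $|rA''|\lesssim\sqrt{A'}$. Therefore
$$
|(R\partial_R-1)\cW_R|\lesssim R\int\Big(A'\cE+\alpha\frac{\nu^2}{r^2}\Big).
$$
As $\int\cE$ is bounded, Lemma \ref{lemmor} shows that for $c_0$ small and $t$ large,
$$
\frac{\dd}{\dd t}\Big(\frac{\cW_{c_0t}}{c_0t}\Big)\ge\frac ct\int_{r\le c_0t}\cE-Ct^{-3/2}.
$$
The quantity being differentiated is bounded, which proves the first assertion. Consequently, for $m(t)=\int\chi(\frac{2r}{c_0t})e$, both $m/t$ and $m'$ are integrable at infinity, so that $m\to0$. Finally, $|j|+|\sigma_r|\lesssim|Dw|+n|\sigma|/r$, and the last term is handled by the interpolation used in Step 1. \qed

\section{Scattering above the frequency $t^{-1/3}$}\label{secnf}

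From now on, $\psi$ is as in Theorem \ref{main}.

\subsection{Estimates on free waves}
Suppose that $F=f(r)e^{im\theta}$ has frequencies at most $\kappa$. The Hankel inversion formula, the bound $|J_m(y)|\lesssim\langle y\rangle^{-1/2}$ and the Cauchy-Schwarz inequality give
\begin{equation}\label{bern}
|F|\lesssim_m\kappa\langle\kappa r\rangle^{-1/2}\|F\|_{L^2}.
\end{equation}
Below, $\Phi=(\varphi,\vartheta)=e^{t\cG}\Phi_0$ denotes a free wave, and $|\Phi|_*=\sum_{k\le2}|\nabla^k\Phi|$.

\begin{lem}\label{lemfree}
Let $K\ge1$.
\begin{itemize}
\item[(i)] If $\Phi$ has frequencies $\sim\kappa\le K$, then $\|r^{1/2}|\Phi|_*\|_{L^4_tL^\infty_r}\lesssim_K\kappa^{-1/4}\|\Phi_0\|_\cX$.
\item[(ii)] If $\Phi$ has frequencies at most $K$, then $\int_1^\infty\int_{r\le c_0t}|\Phi|_*^2\,\frac{\dd t}t\lesssim_K\|\Phi_0\|_\cX^2$.
\item[(iii)] For any $\Phi_0\in\cX$ and $C>0$, the integral of $\varphi^2+\varphi_r^2+\vartheta^2$ over an interval of length $Ct^{1/3}$ tends to $0$ as $t\to\infty$, uniformly in the interval.
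\end{itemize}
\end{lem}

\begin{proof}
The components of $\nabla^k\Phi$ are finite sums of waves $e^{\pm it\lambda(D)}F$, with $F$ as above. Write $\sqrt y\,J_m(y)=\sum_\pm e^{\pm iy}a_\pm(y)$, where $|a_\pm|+|ya_\pm'|\lesssim1$. We have $\lambda''(\xi)\sim_K\xi$ for $0<\xi\lesssim K$. So for a bump function $\phi$ supported away from $0$, van der Corput's lemma gives
$$
\sqrt{rr'}\,\Big|\int_0^\infty e^{it\lambda(\xi)}J_m(\xi r)J_m(\xi r')\phi(\xi/\kappa)\,\xi\dd\xi\Big|\lesssim_K(\kappa|t|)^{-1/2}.
$$
Then (i) follows by $TT^*$ and the Hardy-Littlewood-Sobolev inequality. In the same way, $r^{1/2}|\Phi|_*\lesssim t^{-1/2}$ if $\widehat{\Phi_0}\in C_c^\infty(\R^2\setminus\{0\})$, and (iii) follows by density.

For (ii), let $t\ge2t'$, $|x|\le c_0t$ and $|x'|\le c_0t'$. Then $|x-x'|\le t-t'$, while $|\nabla\lambda|\ge\sqrt2$. By non-stationary phase, the kernel of $e^{i(t-t')\lambda(D)}\chi(|D|/K)^2$ at $(x,x')$ is bounded by $\sum_\kappa\kappa^2\langle\kappa t\rangle^{-3}\lesssim t^{-2}$, the sum being dyadic. This operator thus has norm $\lesssim t'/t$ between the $L^2$ spaces of the two balls. It is also bounded when $t\sim t'$. We conclude by $TT^*$ and Schur's test for the measure $\dd t/t$.
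\end{proof}

\subsection{Very low frequencies}
By \eqref{cons},
\begin{equation}\label{duh}
\frac{\dd}{\dd t}\langle U,\Phi\rangle=\int\Sigma_1\vartheta_r+(\Sigma_1-\Sigma_2)\frac\vartheta r .
\end{equation}
Suppose that $\|\Phi_0\|_\cX=1$ and that $\Phi$ has frequencies at most $\kappa\le1$. Then $|\nabla\vartheta|\lesssim\kappa^{3/2}\langle r\rangle^{-1/2}$ by \eqref{bern}, and Lemma \ref{lemell} gives
\begin{equation}\label{duh2}
\Big|\frac{\dd}{\dd t}\langle U,\Phi\rangle\Big|\lesssim\int_{r\ge1}|\nabla\vartheta|\,e+\kappa^{3/2}\Big(\int\langle r\rangle^{-5/4}\cE\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lemlow}
For $\kappa\le1\le t$,
$$
\|P_{\le\kappa}(U(t)-e^{t\cG}U(0))\|_\cX\lesssim(\kappa^3t)^{1/2},\qquad\|P_{\le\kappa}U(0)\|_\cX\lesssim\kappa^{3/4}.
$$
The potentials $\nu$ and $\Theta=\Delta^{-1}\dv j$ satisfy, for $t\ge1$,
\begin{equation}\label{pot}
|\Theta|+|\nu|\lesssim t^{1/6}r^{-1/2},\qquad\int_{r\ge c_0t/4}r^{-3/2}(\Theta^2+\nu^2)\lesssim t^{-5/6}.
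\end{equation}
\end{lem}

\begin{proof}
By \eqref{ILED} and conservation of energy,
$$
\int_0^t\!\!\int_{r\ge1}r^{-1/2}e\dd t'\lesssim\sum_{R\ \rm dyadic}R^{-1/2}\min(R,t)\lesssim t^{1/2}.
$$
The first bound follows from this and \eqref{duh2}. For the second, let $v=w_0-\rho$, which lies in $L^{8/7}$ thanks to the weight. At $t=0$,
$$
\sigma=2\rho\Re v+|v|^2,\qquad j=\partial_r(\rho\Im v)-2\rho'\Im v+\Im(\overline vv_r),
$$
and Bernstein's inequality applies.

We define $\Theta=\sum\Theta_\kappa$ and write $\nu=\nabla\Delta^{-1}\sigma=\sum\nu_\kappa$ by dyadic decomposition. The corresponding pieces of $U$ have norms $u_\kappa\lesssim\min(1,\kappa^{3/4}+(\kappa^3t)^{1/2})$. By \eqref{bern}, $|\Theta_\kappa|+|\nu_\kappa|\lesssim(\kappa r)^{-1/2}u_\kappa$. Combining this with the $L^2$ bound,
$$
\big\|r^{-3/4}(|\Theta_\kappa|+|\nu_\kappa|)\big\|_{L^2(r\ge c_0t/4)}\lesssim t^{-3/4}\kappa^{-1}\min(1,\sqrt{\kappa t})\,u_\kappa .
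$$
Summing these two estimates over $\kappa$ gives \eqref{pot}.
\end{proof}

\subsection{The normal form}
In the region $r\ge1$, let $N=\Sigma_1-\int_r^\infty\Sigma_2\frac{\dd s}s$. It is bounded in $L^1\cap L^2(1,\infty)$, by Lemma \ref{lemell}(ii). Since $\Theta$ tends to $0$ at infinity, \eqref{cons} gives
$$
\Theta_r=j,\qquad\Theta_t=-L\sigma-N,\qquad\dv\nu=\sigma,\qquad\nu_t=-2j .
$$
We define $(\widetilde\sigma,\widetilde j)=\widetilde U=U-B$, where $B=(B_1,B_2)$ is given by
$$
B_1=\Theta^2+\tfrac12\nu^2+\tfrac14\sigma^2,\qquad B_2=\Theta\nu+\tfrac12\sigma j-\tfrac12\Theta\sigma_r .
$$

\begin{lem}\label{lemnf}
For $r>1$, in the sense of distributions,
\begin{align*}
\widetilde\sigma_t+2\dv\widetilde j&=2\Theta N,\\
\widetilde j_t+\partial_rL\widetilde\sigma&=-\partial_r\big(\Sigma_1-N_2-\tfrac12\sigma N\big)-\frac{\Sigma_2}r+(\nu-\sigma_r)N+\mathcal R,
\end{align*}
where $|\mathcal R|\lesssim r^{-1}(\Theta^2+\nu^2+\sigma^2+\sigma_r^2+\sigma_{rr}^2+j^2+j_r^2)$.
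\end{lem}

\begin{proof}
The first identity is the sum of
\begin{align*}
\partial_tB_1&=-2\Theta\sigma+\Theta\Delta\sigma-2\Theta N-2\nu j-\sigma\dv j,\\
2\dv B_2&=2\Theta\sigma+2\nu j+\sigma\dv j-\Theta\Delta\sigma .
\end{align*}
For the second, we replace $\dv j$, $\Delta$ and $\nu_r$ by $j_r$, $\partial_r^2$ and $\sigma$. Each term lost in this way has a factor $O(1/r)$ and one derivative less, so it obeys the bound stated for $\mathcal R$. Up to such terms,
\begin{align*}
\partial_tB_2&\simeq-\nu\sigma-2\Theta j+\tfrac12\nu\sigma_{rr}+\Theta j_{rr}-jj_r+\tfrac14\sigma\sigma_{rrr}-\tfrac14\sigma_r\sigma_{rr}\\
&\qquad-\nu N+\tfrac12(N\sigma_r-\sigma N_r),\\
\partial_rLB_1&\simeq\nu\sigma+2\Theta j-\tfrac12\nu\sigma_{rr}-\Theta j_{rr}-3jj_r-\tfrac14\sigma\sigma_{rrr}-\tfrac34\sigma_r\sigma_{rr}-\sigma\sigma_r .
\end{align*}
The sum is $-\partial_rN_2-\nu N+\frac12(N\sigma_r-\sigma N_r)$, and we subtract it from \eqref{cons}. The products with three derivatives are well defined, since locally in $r$ they multiply $H^1$ by $H^{-1}$.
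\end{proof}

\begin{prop}\label{prophigh}
There exist $U_+\in\cX$ and a function $\varepsilon(t)\to0$ such that $Z(t)=U(t)-e^{t\cG}U_+$ satisfies, for all $\kappa>0$ and $t\ge1$,
\begin{equation}\label{high}
\|P_{>\kappa}Z(t)\|_\cX\le C(\kappa^3t)^{-1/12}+\varepsilon(t).
\end{equation}
\end{prop}

\begin{proof}
Let $t$ be large and $\chi_t=1-\chi(\frac{4r}{c_0t})$. Let $\Phi$ be a free wave of norm $1$, whose Fourier transform is smooth and supported in $\kappa/2\le|\xi|\le2K$, with $\kappa\le1\le K$. Constants may depend on $K$.

On the support of $\chi_t$, we have $|\Theta|+|\nu|+|\sigma|+|\sigma_r|\lesssim t^{-1/3}$. By \eqref{pot}, \eqref{unif} and Lemma \ref{lemell}(ii), the bound
$$
\int_{r\ge c_0t/4}r^{-1/2}|F|\lesssim t^{-5/6}
$$
holds for each of the functions
$$
F=\Theta N,\quad\nu N,\quad\sigma N,\quad\sigma_rN,\quad\Sigma_1-N_2,\quad\Sigma_2/r,\quad\mathcal R,\quad B/r .
$$
We differentiate $\langle\chi_t\widetilde U,\Phi\rangle$ with the help of Lemma \ref{lemnf}, and move all the derivatives onto $\chi_t$ and $\Phi$. The commutators with $\chi_t$ are supported in $c_0t/4\le r\le c_0t/2$, and contribute $O(t^{-1}(|U|+|B|)|\Phi|_*)$ to the integrand. Hence
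$$
\Big|\frac{\dd}{\dd t}\langle\chi_t\widetilde U,\Phi\rangle\Big|\lesssim t^{-5/6}\|r^{1/2}|\Phi|_*\|_{L^\infty}+\frac1t\int_{r\le c_0t}\cE^{1/2}|\Phi|_* .
$$
We integrate over $[t,\infty)$. By Lemma \ref{lemfree}(i), summed over dyadic frequencies, the first term gives $t^{-1/12}\kappa^{-1/4}$. By Lemma \ref{lemfree}(ii) and \eqref{PE}, the second gives a quantity which tends to $0$ uniformly in $\kappa$ and $\Phi$.

It remains to replace $\chi_t\widetilde U$ by $U$. First, $\|(1-\chi_t)U\|_\cX\to0$ by \eqref{PE}. Second, each term of $\nabla B_1$ and $\dv B_2$ is the product of one of $\Theta,\nu,\sigma$ with a function which is bounded in $L^2$. So
$$
\|\nabla(\chi_tB_1)\|_{L^2}+\|\dv(\chi_tB_2)\|_{L^2}\lesssim t^{-1/3},\qquad|\langle\chi_tB,\Phi\rangle|\lesssim(\kappa^3t)^{-1/3}.
$$
By duality, if $t'\ge t\ge\kappa^{-3}$,
$$
\big\|P_{>\kappa}P_{\le K}\big(e^{-t'\cG}U(t')-e^{-t\cG}U(t)\big)\big\|_\cX\lesssim_K(\kappa^3t)^{-1/12}+o(1),
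$$
where the term $o(1)$ does not depend on $\kappa$ or $t'$. The bounded family $e^{-t\cG}U(t)$ therefore converges weakly to some $U_+$, and strongly on each annulus of frequencies. Since $\|P_{>K}U(t)\|_\cX\lesssim K^{-1}$ by \eqref{unif}, we get $P_{>1}Z(t)\to0$. Taking $K=1$ and $t'\to\infty$ above gives \eqref{high}, which is trivial if $\kappa^3t\le1$.
\end{proof}

\section{Rigidity for the cylindrical KdV equation}\label{secrig}

This section proves Theorem \ref{rigid}. Primes denote $x$ derivatives, and $[f,g]=fg'-f'g$. The function $q=\frac12s^{-1/2}a$ solves
$$
\mathcal D(q):=q_s+\frac q{2s}+\frac14(q'''-6qq')=0 .
$$
For $z\in\mathbb C$, we consider the equation
\begin{equation}\label{stark}
\Psi''=W\Psi,\qquad W=q+\frac{x-z}{3s}.
\end{equation}

\subsection{Jost solutions}
Let $\ell=(3s)^{1/3}$ and $y=(x-z)/\ell$. When $q=0$, \eqref{stark} is solved by
$$
\Psi_0=\ell^{1/2}\operatorname{Ai}(y),\qquad\Xi_0^\pm=\pi\ell^{1/2}(\operatorname{Bi}\pm i\operatorname{Ai})(y),\qquad[\Psi_0,\Xi_0^\pm]=1 .
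$$
The function $\mathsf h=\frac23\Re y^{3/2}$, defined with the principal branch, is nondecreasing in $x$. The asymptotics of Airy functions \cite[Chapter 9]{NIST} give, for $\pm\Im z\ge0$ and $k=0,1$,
\begin{equation}\label{airy}
e^{\mathsf h}|\partial_x^k\Psi_0|+e^{-\mathsf h}|\partial_x^k\Xi_0^\pm|\lesssim\ell^{1/2-k}\langle y\rangle^{k/2-1/4}.
\end{equation}
The kernel $G(x,x')=\Psi_0(x)\Xi_0^\pm(x')-\Xi_0^\pm(x)\Psi_0(x')$ does not depend on the sign. We define solutions of \eqref{stark} by the Volterra equations
$$
\Psi=\Psi_0+\int_x^\infty Gq\Psi\dd x',\qquad\Xi^\pm=\Xi_0^\pm-\int_{-\infty}^xGq\,\Xi^\pm\dd x' .
$$
By \eqref{airy} and the monotonicity of $\mathsf h$, the $m$-th terms of the Volterra series obey \eqref{airy} with an extra factor $(C\omega)^m/m!$. Here, by H\"older's inequality,
\begin{equation}\label{omega}
\omega=\ell\int_\R\langle y\rangle^{-1/2}|q|\dd x\lesssim(\ell+|\Im z|)^{\frac12-\frac1p}\|a(s)\|_{L^p}.
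\end{equation}
Thus $\Psi$ is entire in $z$, and $\Xi^\pm$ is analytic in $\pm\Im z>0$ and continuous up to the real axis. These functions satisfy \eqref{airy} with a factor $e^{C\omega}$, and depend continuously on $q\in L^p$. Moreover, $\Psi-\Psi_0$ as $x\to+\infty$, and $\Xi^\pm-\Xi_0^\pm$ as $x\to-\infty$, obey \eqref{airy} with a factor $o(1)$. It follows that
\begin{equation}\label{jost}
\mathsf a^\pm(s,z):=[\Psi,\Xi^\pm]=1+\int_\R q\Psi\Xi_0^\pm\dd x=1+O(\omega e^{C\omega}).
\end{equation}

\subsection{Conservation of the Wronskian}

\begin{lem}\label{lemcons}
The functions $\mathsf a^\pm(s,z)$ do not depend on $s\in J$.
\end{lem}

\begin{proof}
We drop the sign. Let first $q$ be any function which is smooth and compactly supported in $x$, and Lipschitz in $s$. Set
$$
\mathcal A=\frac q2-\frac{x-z}{3s},\qquad\dot f=f_s-\mathcal Af'+\frac12\mathcal A'f .
$$
If $f$ solves \eqref{stark}, then
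$$
\dot f''-W\dot f=\Big(W_s+\frac12\mathcal A'''-2W\mathcal A'-W'\mathcal A\Big)f=\mathcal D(q)f .
$$
The explicit form of $\Psi_0$ and $\Xi_0$ shows that $\dot\Psi=0$ to the right of the support of $q$, and that $\dot\Xi=0$ to its left. The map $f\mapsto\mathcal Af'-\frac12\mathcal A'f$ acts on the pair $(f,f')$ by a traceless matrix. Hence $\partial_s\mathsf a=[\dot\Psi,\Xi]+[\Psi,\dot\Xi]$. Evaluating to the right of the support, we get
\begin{equation}\label{var}
\partial_s\mathsf a=\int_\R\mathcal D(q)\,\Psi\Xi\dd x .
\end{equation}

Now let $q$ be the given solution. We apply \eqref{var} to $\chi_Mq^\delta$, where the superscript denotes mollification in $x$ and $\chi_M=\chi(|x|/M)$. We have
$$
\mathcal D(\chi_Mq^\delta)=\tfrac14\big((\chi_Mq^\delta)'''-\chi_M(q^\delta)'''\big)-\tfrac34\big((\chi_Mq^\delta)^2-\chi_M(q^2)^\delta\big)'-\tfrac34\chi_M'(q^2)^\delta .
$$
By \eqref{airy}, the corresponding product $\Psi\Xi$ is bounded in $L^{p'}\cap W^{1,\infty}$, uniformly in $M$, $\delta$, and $s$ in a compact subset of $J$. As $M\to\infty$, the first term above tends to $0$ in $L^p$, and the third in $L^1$. We integrate the second by parts. Thus
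$$
\limsup_{M\to\infty}|\partial_s\mathsf a|\lesssim\|(q^\delta)^2-(q^2)^\delta\|_{L^1},
$$
and this tends to $0$ with $\delta$. We integrate in $s$ and use dominated convergence, together with the continuity of $\mathsf a$ with respect to $q\in L^p$.
\end{proof}

\subsection{End of the proof of Theorem \ref{rigid}}
Fix $z$ with $\pm\Im z>0$. By \eqref{omega} and the hypothesis, $\inf_J\omega=0$. So \eqref{jost} and Lemma \ref{lemcons} give $\mathsf a^\pm=1$. By continuity, this holds on the closed half-planes, for every $s\in J$.

Fix $s$, and let $z$ be real. Since $[\Psi,\Xi^+-\Xi^-]=0$, we have $\Xi^+-\Xi^-=c\Psi$ for some constant $c$. It is given by $c=-[\Xi^-,\Xi^+]$. Letting $x\to-\infty$, where $\mathsf h=0$, we find $c=-[\Xi_0^-,\Xi_0^+]=2\pi i$. Since also $\Xi_0^+-\Xi_0^-=2\pi i\Psi_0$, the two functions
$$
z\longmapsto\Psi_0\Xi^\pm-\Psi\Xi_0^\pm
$$
agree on the real axis, for each fixed $x$. Together they form an entire function. It is $O(\langle y\rangle^{-1/2})$ by \eqref{airy}, because $\omega$ is bounded in $z$. By Liouville's theorem, it vanishes.

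Finally, take $z=i$, so that $\Psi_0$ has no zeros. Then $\Psi=m\Psi_0$ and $\Xi^+=m\Xi_0^+$, for the same $C^1$ function $m(x)$. Taking Wronskians gives $m^2=1$. Hence $\Psi=\pm\Psi_0$, and $q=0$ by \eqref{stark}. \qed

\section{The critical frequency}\label{secend}

\subsection{No energy concentrates at the scale $t^{1/3}$}

\begin{prop}\label{propnc}
For every $M$, as $t\to\infty$,
$$
\sup_{c_0t/2\le r_0\le Mt}\ \int_{|r-r_0|\le t^{1/3}}e(t)\longrightarrow0 .
$$
\end{prop}

\begin{proof}
Suppose that these integrals are bounded below along a sequence $(t,r_0)=(T_k,r_k)$, with $T_k\to\infty$ and $r_k/T_k\to s_*\ge c_0/2$. We write $T=T_k$.

\step{Step 1: moving frames.} For a sign $\pm$ to be chosen, we set
\begin{gather*}
t=T\tau,\qquad r=r_k\pm\sqrt2\,(t-T)-T^{1/3}x,\qquad s(\tau)=s_*\pm\sqrt2(\tau-1),\\
a_k(\tau,x)=T^{1/6}r^{1/2}(\sigma\pm\sqrt2\,j),\qquad b_k(\tau,x)=T^{1/6}r^{1/2}(\sigma\mp\sqrt2\,j).
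\end{gather*}
The time $\tau$ ranges over $I=\{\tau>0:s(\tau)>0\}$, and $r/T\to s(\tau)$ locally uniformly. The functions $a_k$ and $b_k$ are bounded in $L^2(\dd x)$.

For $\Lambda>0$, we decompose
$$
U=e^{t\cG}U_++P_{\le\Lambda T^{-1/3}}Z+P_{>\Lambda T^{-1/3}}Z .
$$
Consider the contributions of these three terms to $(a_k,b_k)$, on a bounded interval in $x$, and locally uniformly in $\tau\in I$.
\begin{itemize}
\item The first tends to $0$ in $L^2$, by Lemma \ref{lemfree}(iii).
\item The second has an $x$ derivative of size at most $C\Lambda+o(1)$ in $L^2$.
\item The third has size at most $C(\Lambda^3\tau)^{-1/12}+o(1)$ in $L^2$, by \eqref{high}.
\end{itemize}
The constant $C$ does not depend on the interval. Hence $a_k(\tau)$ and $b_k(\tau)$ are precompact in $L^2_{\rm loc}$, locally uniformly in $\tau$. The same decomposition shows that $T^{1/6}r^{1/2}\sigma_r\to0$ in $L^2_{\rm loc}$, since the second term now contributes $O(\Lambda T^{-1/3})$. By Lemma \ref{lemell}(ii), we can therefore choose the sign so that, along a subsequence, $\|a_k(1)\|_{L^2(-1,1)}$ is bounded below.

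\step{Step 2: the limit equation.} From \eqref{cons},
$$
(\partial_t\pm\sqrt2\partial_r)\big[r^{1/2}(\sigma\pm\sqrt2j)\big]=\pm\frac{\sigma\mp\sqrt2j}{\sqrt{2r}}\pm\sqrt{2r}\Big(\frac12\partial_r\Delta\sigma-\partial_r\Sigma_1-\frac{\Sigma_2}r\Big).
$$
Let $s_k=r/T$ and $n_k=T^{1/3}r\Sigma_1$, which is bounded in $L^1(\dd x)$. In the new variables,
\begin{equation}\label{ak}
\pm\partial_\tau a_k=\frac{b_k}{\sqrt2\,s_k}-\frac1{2\sqrt2}\partial_x^3(a_k+b_k)+\sqrt2\,\partial_x(s_k^{-1/2}n_k)+O(T^{-2/3}).
\end{equation}
The error comes from $\Sigma_2$ and from differentiating powers of $r$. It consists of at most two derivatives of functions of size $T^{-2/3}$ in $L^1+L^2$. By the Arzel\`a-Ascoli theorem, a subsequence of $a_k$ converges in $C_{\rm loc}(I;L^2_{\rm loc})$ to some $a\in L^\infty(I;L^2)$, and $a(1)\neq0$.

The function $b_k$ solves an equation of the same form, with $\partial_\tau$ replaced by $\partial_\tau\pm v_k\partial_x$, where $v_k=2\sqrt2\,T^{2/3}$. Let $\beta_k$ be its convolution in $x$ with a fixed test function. Then $(\partial_\tau\pm v_k\partial_x)\beta_k=O(1)$ throughout the region $r\sim T$. We compare $\beta_k(\tau,x)$ with $\beta_k(\tau+\tau',x\pm v_k\tau')$, and average over $\tau'\in[0,\epsilon]$. For a compact interval $I'\subset I$ and $\epsilon$ small, this gives
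$$
\int_{I'}\beta_k(\tau,x)^2\dd\tau\lesssim\epsilon^2+\frac1{\epsilon v_k},
$$
locally uniformly in $x$. Together with Step 1, this shows that $b_k\to0$ in $L^2_{\rm loc}(I\times\R)$.

By Lemma \ref{lemell}(ii), it follows that $n_k\to\frac38a^2$ in $L^1_{\rm loc}$. Since $\pm\partial_\tau=\sqrt2\,\partial_s$, the limit of \eqref{ak} is exactly \eqref{cKdV}, for either sign.

\step{Step 3: the limit starts from zero.} We claim that there is $\tau_1\in[0,1)$ such that $(\tau_1,1]\subset I$ and $a(\tau)\rightharpoonup0$ as $\tau\downarrow\tau_1$.

If $s(0)<0$, we choose $\tau_1$ with $0<s(\tau_1)<c_0\tau_1/2$. Then $a(\tau_1)=0$ by \eqref{PE}.

If $s(0)\ge0$, we take $\tau_1=0$. We split $U$ at frequency $\Lambda T^{-1/3}$ and test against $\phi\in C_c^\infty(\R)$. Lemma \ref{lemlow} bounds the low frequencies, and an integration by parts bounds the high ones:
$$
\Big|\int_\R a(\tau)\phi\dd x\Big|\lesssim(\Lambda^3\tau)^{1/2}\|\phi\|_{L^2}+\Lambda^{-1}\|\phi'\|_{L^2}.
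$$
We let $\tau\to0$ and then $\Lambda\to\infty$.

\step{Step 4: an $L^p$ bound.} Let $a^{(\xi)}$ be the smooth Littlewood-Paley piece of $a(\tau)$ at the dyadic frequency $\xi$, and let $m=\xi\tau^{1/3}$. Step 1 gives $\|a^{(\xi)}\|_{L^2}\lesssim\Lambda/\xi+(\Lambda^3\tau)^{-1/12}$. With $\Lambda=\xi m^{-1/5}$, we obtain
$$
\|a^{(\xi)}\|_{L^2}\lesssim\langle m\rangle^{-1/5}.
$$
Next we write Duhamel's formula from $\tau_1$, where the data vanish. The term $a^2$ is bounded in $L^1$, and $\int_{\tau_1}^\tau s(\tau')^{-1/2}\dd\tau'\lesssim\tau^{1/2}$. At frequency $\xi$, the kernel of $\partial_xe^{\tau'\partial_x^3}$ has $L^1$ norm $\lesssim\xi\langle\xi^3\tau'\rangle$. Hence
$$
\|a^{(\xi)}\|_{L^1}\lesssim\tau^{1/6}m\langle m\rangle^3 .
$$
We interpolate these bounds, with weight $\frac1{25}$ on the second. For $p=\frac{25}{13}$ and $\tau\in(\tau_1,1]$, this gives
$$
\|a(\tau)\|_{L^p}\lesssim\tau^{1/150}\sum_\xi m^{1/25}\langle m\rangle^{-9/125}\lesssim\tau^{1/150}.
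$$
In both cases of Step 3, the infimum of $\|a\|_{L^p}$ is zero, on $(0,1]$ if $\tau_1=0$ and on $[\tau_1,1]$ otherwise. Theorem \ref{rigid} gives $a(1)=0$, which is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Fix $\Lambda\ge1$ and let $\kappa=\Lambda T^{-1/3}$. We claim that
\begin{equation}\label{last}
\|P_{\le\kappa}(U(T)-e^{T\cG}U(0))\|_\cX\longrightarrow0\qquad\mbox{as }T\to\infty .
\end{equation}
Let $\Phi$ be a free wave of norm $1$ with frequencies at most $\kappa$. We integrate \eqref{duh2} over $[0,T]$. Fix $\epsilon$ small and $M$ large. The terms $o(1)$ below refer to $T\to\infty$, and are uniform in $\Phi$.

As in Lemma \ref{lemlow}, the times $t\le\epsilon T$ contribute $O((\Lambda^3\epsilon)^{1/2})$. On $[\epsilon T,T]$, the last term of \eqref{duh2} contributes $o(1)$, because the integral in \eqref{ILED} converges. We split the remaining term $\int|\nabla\vartheta|e$ into three regions.
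\begin{itemize}
\item By \eqref{ILED} and \eqref{PE}, the region $1\le r\le c_0t/2$ contributes at most $\kappa^{3/2}\sum_RR^{-1/2}\min(R,o(T))=o(1)$.
\item The region $r\ge Mt$ contributes at most $\kappa^{3/2}\int_0^T(Mt)^{-1/2}\dd t\lesssim\Lambda^{3/2}M^{-1/2}$.
\item We cover $c_0t/2\le r\le Mt$ by consecutive intervals $I$ of length $T^{1/3}$. By Sobolev's inequality in one dimension,
$$
\sum_I\sup_I|\nabla\vartheta|^2\lesssim\frac1{\epsilon T}\big(T^{-1/3}\|\nabla\vartheta\|_{L^2}^2+T^{1/3}\|\nabla^2\vartheta\|_{L^2}^2\big)\lesssim_{\epsilon,\Lambda}T^{-2}.
$$
By Cauchy-Schwarz, the integral over this region is at most $CT^{-1}(E\sup_I\int_Ie)^{1/2}$. By Proposition \ref{propnc}, its time integral is $o(1)$.
\end{itemize}
Letting $\epsilon\to0$ and $M\to\infty$ proves \eqref{last}.

Since $P_{\le\kappa}U(0)$ and $P_{\le\kappa}U_+$ tend to $0$ with $\kappa$, \eqref{last} shows that $P_{\le\kappa}Z(T)\to0$. By \eqref{high},
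$$
\limsup_{T\to\infty}\|Z(T)\|_\cX\lesssim\Lambda^{-1/4}.
$$
As $\Lambda$ is arbitrary, $Z(T)\to0$. By \eqref{PE} and Lemma \ref{lemell}(ii), $\|U(t)\|_\cX^2\to E$, so that $\|U_+\|_\cX^2=E$. This proves (i).

For (ii), we have $|\sigma|\lesssim t^{-1/2}$ for $r\ge c_0t/4$. In the complementary region, $\sigma\to0$ uniformly, by interpolation between \eqref{PE} and \eqref{unif}. Since $||w|-\rho|^2\le|\sigma|$, the first assertion follows. Finally, for $r\le R$ and $R\geq1$,
$$
\Big|w(t,r)-\frac{w(t,1)}{\rho(1)}\rho(r)\Big|\lesssim_R\int_0^R|Dw|\dd s .
$$
The right-hand side tends to $0$, because $Dw$ is bounded and tends to $0$ in $L^2_{\rm loc}$. We take for $\gamma(t)$ the argument of $w(t,1)$. \qed

\begin{thebibliography}{99}

\bibitem{Be} C. Bennewitz, A proof of the local Borg-Marchenko theorem, \emph{Comm. Math. Phys.} 218 (2001).

\bibitem{BGSS} F. B\'ethuel, P. Gravejat, J.-C. Saut and D. Smets, On the Korteweg-de Vries long-wave approximation of the Gross-Pitaevskii equation I, \emph{Int. Math. Res. Not.} (2009).

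\bibitem{BS} F. B\'ethuel and D. Smets, A remark on the Cauchy problem for the 2D Gross-Pitaevskii equation with nonzero degree at infinity, \emph{Differential Integral Equations} 20 (2007).

\bibitem{CD} F. Calogero and A. Degasperis, Solution by the spectral-transform method of a nonlinear evolution equation including as a special case the cylindrical KdV equation, \emph{Lett. Nuovo Cimento} 23 (1978).

\bibitem{CEQ} X. Chen, C. M. Elliott and T. Qi, Shooting method for vortex solutions of a complex-valued Ginzburg-Landau equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 124 (1994).

\bibitem{CR} D. Chiron and F. Rousset, The KdV/KP-I limit of the nonlinear Schr\"odinger equation, \emph{SIAM J. Math. Anal.} 42 (2010).

\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, Estimates for the Gross-Pitaevskii equation linearized around a vortex, arXiv:2503.02953.

\bibitem{GPS} P. Gravejat, E. Pacherie and D. Smets, On the stability of the Ginzburg-Landau vortex, \emph{Proc. Lond. Math. Soc.} 125 (2022).

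\bibitem{GHN} Z. Guo, Z. Hani and K. Nakanishi, Scattering for the 3D Gross-Pitaevskii equation, \emph{Comm. Math. Phys.} 359 (2018).

\bibitem{GNT1} S. Gustafson, K. Nakanishi and T.-P. Tsai, Scattering for the Gross-Pitaevskii equation, \emph{Math. Res. Lett.} 13 (2006).

\bibitem{GNT2} S. Gustafson, K. Nakanishi and T.-P. Tsai, Global dispersive solutions for the Gross-Pitaevskii equation in two and three dimensions, \emph{Ann. Henri Poincar\'e} 8 (2007).

\bibitem{GNT3} S. Gustafson, K. Nakanishi and T.-P. Tsai, Scattering theory for the Gross-Pitaevskii equation in three dimensions, \emph{Commun. Contemp. Math.} 11 (2009).

\bibitem{HH} R.-M. Herv\'e and M. Herv\'e, \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg-Landau, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).

\bibitem{HPS} J. Hornick, D. E. Pelinovsky and G. Schneider, On the long-wave approximation of solitary waves in cylindrical coordinates, \emph{Nonlinear Differ. Equ. Appl.} 32 (2025).

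\bibitem{IS} A. Its and V. Sukhanov, Large time asymptotics for the cylindrical Korteweg-de Vries equation I, \emph{Nonlinearity} 33 (2020).

\bibitem{KV} R. Killip and M. Visan, KdV is well-posed in $H^{-1}$, \emph{Ann. of Math.} 190 (2019).

\bibitem{Kim} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.

\bibitem{KY} Y. S. Kivshar and X. Yang, Ring dark solitons, \emph{Phys. Rev. E} 50 (1994).

\bibitem{LM} L. Lassoued and P. Mironescu, Ginzburg-Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} 77 (1999).

\bibitem{LPPSS} J. L\"uhrmann, J. M. Palacios, F. Pusateri, W. Schlag and S. Shahshahani, Asymptotic stability of the degree-one vortex in the abelian Yang-Mills-Higgs model, arXiv:2608.10610.

\bibitem{LSS} J. L\"uhrmann, W. Schlag and S. Shahshahani, On the Gross-Pitaevskii evolution linearized around the degree-one vortex, arXiv:2503.07345.

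\bibitem{MM} Y. Martel and F. Merle, A Liouville theorem for the critical generalized Korteweg-de Vries equation, \emph{J. Math. Pures Appl.} 79 (2000).

\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{SS} I. M. Sigal and A. Soffer, Long-range many-body scattering, \emph{Invent. Math.} 99 (1990).

\bibitem{WX} M. I. Weinstein and J. Xin, Dynamic stability of vortex solutions of Ginzburg-Landau and nonlinear Schr\"odinger equations, \emph{Comm. Math. Phys.} 180 (1996).

\end{thebibliography}

\end{document}
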